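\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Kodaira dimension of aspherical manifolds]{Abelian normal subgroups, non-zero degree maps and the Kodaira dimension of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the fundamental group of an aspherical complex projective $n$-fold has an abelian normal subgroup of rank $r$, then its Kodaira dimension is at most $n-r/2$. No curvature, linearity or residual finiteness is assumed. When the canonical bundle is semiample, as the abundance conjecture predicts, equality holds for the largest $r$. Among such manifolds the Kodaira dimension is therefore determined by the fundamental group, it is monotone under continuous maps of non-zero degree, and the Conner--Raymond conjecture holds.
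\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The Kodaira dimension $\kappa(X)$ is the basic invariant in the classification of projective manifolds, and it is an old problem to decide how much of it is topological. For surfaces it is a diffeomorphism invariant \cite{FQ}. In higher dimensions it is not \cite{CL, Ra}. For aspherical manifolds, whose homotopy type is determined by the fundamental group, the problem is to read $\kappa(X)$ from $\pi_1(X)$.

One direction is well understood, following Koll\'ar \cite{Ko}. If $X$ is aspherical of dimension $n$ and $K_X$ is semiample, the general fibre of the Iitaka fibration is covered by an abelian variety. This produces an abelian normal subgroup of rank $2(n-\kappa(X))$. The difficulty is the converse: one has to show that an abstract abelian normal subgroup forces the Kodaira dimension to drop.

For surfaces, general type is excluded because such a subgroup makes the Euler characteristic vanish \cite{Go, Ro}. In higher dimensions, the related results we know need more structure. They concern non-positive bisectional curvature \cite{WZ}, particular homotopy types (see the survey \cite{Ca}), or holomorphic one-forms without zeros \cite{PS}. To obtain such one-forms from homotopy data one runs into the question of Bobadilla and Koll\'ar, studied for aspherical targets in \cite{LMW}. In this paper we prove the converse in general.

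\begin{theorem}\label{main}
Let $X$ be an aspherical projective manifold of dimension $n$. If $\pi_1(X)$ has an abelian normal subgroup of rank $r$, then
$$\kappa(X)\le n-\frac r2 .$$
In particular, if $X$ is of general type, then $\pi_1(X)$ has no non-trivial elementary amenable normal subgroup.
\end{theorem}

For a group $\Gamma$, let $a(\Gamma)$ be the largest rank of an abelian normal subgroup.

\begin{theorem}\label{formula}
Let $X$ be an aspherical projective manifold of dimension $n$ with $K_X$ semiample.
\begin{enumerate}
\item $\kappa(X)=n-\frac12a(\pi_1(X))$.
\item If $f:X\to Y$ is a continuous map of non-zero degree to an aspherical projective $n$-fold, then $\kappa(X)\ge\kappa(Y)$.
\item The centre of $\pi_1(X)$ is free abelian of rank $2\dim\Aut^0(X)$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is unconditional, but we do not remove the semiampleness from Theorem \ref{formula}. An aspherical projective manifold has no rational curves, so $K_X$ is nef by Mori's theorem, and the abundance conjecture says that the hypothesis always holds. It does hold if $n\le3$, and by \cite{Lai} if $\kappa(X)\ge n-3$. By part (3), a non-trivial centre gives a circle action. This is the Conner--Raymond conjecture, which fails for general closed aspherical manifolds \cite{CWY}.

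Here is an outline of the proof of Theorem \ref{main}. Let $A$ be the normal subgroup. If $A$ acts in a unitary representation without almost invariant vectors, the twisted cohomology of $X$ vanishes. The K\"ahler identities and an $L^2$-index theorem turn this into relations on the Todd class, and hence on $K_X$. This is enough when $A$ is central. In general we show that $A$ underlies a variation of Hodge structure of weight one, and we work on a fibre of the period map, along which $A$ is central. The vanishing is carried to the fibre by bounded holomorphic functions. It is then extended from torsion characters of $A$ to all non-trivial characters by the rigidity of orbit closures on tori.

Throughout, $X$ is an aspherical projective manifold of complex dimension $n$, $\Gamma=\pi_1(X)$, and $\omega$ is an ample class. We identify the cohomology of $X$ with that of $\Gamma$. As $\Gamma$ has finite cohomological dimension, its abelian subgroups are torsion free of finite rank.

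\section{Acyclic representations and the Todd class}

\subsection{Acyclic representations}
Let $M$ be a connected compact K\"ahler manifold with a homomorphism from $\pi_1(M)$ to a countable group $\Pi$. A unitary representation $U$ of $\Pi$, of any dimension, gives a flat Hilbert bundle on $M$.

\begin{definition}
$U$ is acyclic on $M$ if the ordinary (unreduced) cohomology $H^*(M;U)$ is zero.
\end{definition}

This cohomology is computed by smooth $U$-valued forms, by the holomorphic de Rham complex, or by the cochains of a triangulation. The last description shows that $U$ is acyclic if and only if the combinatorial Laplacian, a fixed matrix over $\Z\Pi$, is invertible in $U$. So an ultrapower of an acyclic representation is acyclic, and an ultraproduct of non-acyclic representations is not acyclic.

\begin{lemma}\label{dolb}
If $U$ is acyclic on $M$, then the complexes of $U$-valued $L^2$ forms $(L^2\Omega^{p,\bullet}(M;U),\bar\partial)$ are exact.
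\end{lemma}
\begin{proof}
It suffices to show that $\Delta_{\bar\partial}$ is invertible. Otherwise there are forms $v_j$ of norm one with spectrum in $[0,1/j]$. By elliptic estimates they are bounded in every $C^k$. They thus define a non-zero smooth form $v$ with values in an ultrapower of $U$, and $\Delta_{\bar\partial}v=0$. Since $\Delta_d=2\Delta_{\bar\partial}$, the form $v$ is closed and coclosed, so it is not exact. This contradicts the acyclicity of the ultrapower.
\end{proof}

\begin{lemma}\label{koszul}
Let $A$ be an abelian normal subgroup of $\Gamma$ and $W$ a unitary representation of $\Gamma$. Suppose $T=\sum_i(a_i^{-1}-1)(a_i-1)$ is invertible on $W$ for some $a_1,\dots,a_m\in A$. Then $W$ is acyclic on $X$.
\end{lemma}
\begin{proof}
Each $a_i$ acts as the identity on $H^*(A;W)$. So the automorphism $T$ of the $A$-module $W$ induces zero, and $H^*(A;W)=0$. Now use the Hochschild--Serre spectral sequence.
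\end{proof}

\subsection{A vanishing theorem}
The next argument twists by a line bundle of small curvature. This is the Vafa--Witten trick as used by Gromov \cite{Gr}; see also \cite{Ma, HS}.

\begin{prop}\label{index}
Let $F$ be a non-trivial finite normal subgroup of $\Pi$. Suppose every unitary representation of $\Pi$ without non-zero $F$-fixed vectors is acyclic on $M$. Then
$$\int_M\Td(M)\, x=0$$
for every $x$ in the subring of $H^*(\Pi;\R)$ generated by $1$, $H^1$ and $H^2$.
\end{prop}
\begin{proof}
An element of even degree in this subring is a polynomial in classes of degree two. By polarization, it is enough to show that the polynomial $I(t)=\int_M\Td(M)e^{t\alpha}$ is zero for each $\alpha\in H^2(\Pi;\R)=H^2(\Pi/F;\R)$.

Let $\widehat M\to M$ be the associated $\Pi$-covering. A group cocycle $c$ representing $\alpha$ and a partition of unity give a real one-form $\eta$ and real functions $h_\gamma$, $\gamma\in\Pi/F$, on $\widehat M/F$ with the following properties: $d\eta$ descends to a form representing $\alpha$ on $M$, $\gamma^*\eta-\eta=dh_\gamma$, and the coboundary of $h$ is $c$. Let $D_t$ be the operator $\bar\partial+\bar\partial^*$ on $(0,\bullet)$-forms on $\widehat M$, twisted by the connection $d-2\pi it\eta$. The factors $e^{2\pi ith_\gamma}$ define a projective unitary action of $\Pi$ that commutes with $D_t$, and $F$ acts by deck transformations.

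By the $L^2$-index theorem for projective actions \cite{Gr, Ma}, the $\Pi$-index of $D_t$ is $I(t)$. The same theorem on $\widehat M/F$ shows that the $F$-invariant forms contribute $I(t)/|F|$. So if $I\not\equiv0$, there are $t_j\to0$ and forms $u_j$ of $L^2$ norm one with $D_{t_j}u_j=0$ and with $F$-average zero.

Put $v_j=(\gamma\cdot u_j)_{\gamma\in\Pi}$. This is a form on $\widehat M$ with values in the orthogonal complement $U_j$ of the $F$-invariant functions in $\ell^2(\Pi)$. It has norm one on a fundamental domain and solves $D_{t_j}v_j=0$. Up to the factors $e^{2\pi it_jh_\gamma}$, it is equivariant for a projective representation on $U_j$ with multiplier $e^{\pm2\pi it_jc}$. On compact sets, $D_{t_j}\to D_0$ and the $v_j$ are bounded in every $C^k$. The multipliers tend to $1$ pointwise, so the ultraproduct $U$ of the $U_j$ is a unitary representation of $\Pi$. The average over $F$ is zero on it. The $v_j$ define a non-zero harmonic $U$-valued form on $M$, contrary to the hypothesis.
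\end{proof}

We will use the following remark twice. Suppose an abelian normal subgroup $A$ of $\Gamma$ has rank $r$ and is the normal closure of one element. Since $\Gamma$ is finitely generated, there are a basis of $A\otimes\Q$ and an integer $N$ with
\begin{equation}\label{N}
\Z^r\subset A\subset\Z[1/N]^r .
\end{equation}
So $A/\ell A$ has order $\ell^r$ for each prime $\ell$ not dividing $N$.

\begin{cor}\label{descend}
If $A$ is a non-trivial abelian normal subgroup of $\Gamma$, then $\int_X\alpha^n=0$ for every $\alpha\in H^2(\Gamma/A;\R)$.
\end{cor}
\begin{proof}
We may shrink $A$ so that \eqref{N} holds. For a prime $\ell\nmid N$, take $\Pi=\Gamma/\ell A$ and $F=A/\ell A$. In a representation without $F$-fixed vectors, $\sum_{a\in F}(a^{-1}-1)(a-1)=2|F|$. Apply Lemma \ref{koszul} and Proposition \ref{index}.
\end{proof}

\section{Abelian normal subgroups and period maps}

In this section $A$ is an abelian normal subgroup of $\Gamma$ of rank $r$. We write $V=A\otimes\Q$, on which $\Gamma$ acts by conjugation.

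\subsection{Contraction and splitting}
Let $W$ be a finite dimensional representation of $\Gamma/A$ in characteristic zero. The endomorphism of $A\rtimes\Gamma$ that multiplies $A$ by $m$ acts by $m^q$ on the $q$-th row of the Hochschild--Serre spectral sequence. Its eigenspaces give a decomposition
$$H^j(A\rtimes\Gamma;W)=\bigoplus_qH^{j-q}(\Gamma;\textstyle\bigwedge^qV^*\otimes W)$$
compatible with products. Let $\mu:A\rtimes\Gamma\to\Gamma$ be the homomorphism $(a,\gamma)\mapsto a\gamma$. The component of $\mu^*x$ with $q=0$ is $x$. The component with $q=1$ defines the {\it contraction}
$$\iota:H^j(\Gamma;W)\to H^{j-1}(\Gamma;V^*\otimes W).$$
It satisfies the graded Leibniz rule. For $j=1$ it is the restriction to $A$, with values in $\operatorname{Hom}_\Gamma(V,W)$.

\begin{lemma}\label{iota}
If $\alpha\in H^2(\Gamma;\Q)$ and $\iota\alpha=0$, then $\alpha$ is pulled back from $\Gamma/A$.
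\end{lemma}
\begin{proof}
Let $\widetilde\Gamma$ be the central extension of $\Gamma$ by $\Q$ with class $\alpha$, and let $\widetilde A$ be the preimage of $A$. On $H^2(A;\Q)=\bigwedge^2V^*$ the contraction is injective, so $\alpha|_A=0$ and there is a splitting $\sigma:A\to\widetilde A$. The class $\mu^*\alpha-\alpha$ is that of the central extension $\widetilde A\rtimes\Gamma$ of $A\rtimes\Gamma$. Hence $\iota\alpha$ is represented, up to sign, by the cocycle $\gamma\mapsto\gamma\sigma\gamma^{-1}-\sigma\in V^*$. We can therefore choose $\sigma$ equivariant. Then $\widetilde\Gamma/\sigma(A)$ is a central extension of $\Gamma/A$ that pulls back to $\widetilde\Gamma$.
\end{proof}

The use of the hard Lefschetz theorem below goes back to Blanchard \cite{Bl}.

\begin{prop}\label{split}
The representation $V$ is completely reducible, and there is $b\in H^1(\Gamma;V)$ with $\iota b=\mathrm{id}_V$. Moreover, $A$ contains a subgroup isomorphic to $\Z^r$ that is normal in $\Gamma$.
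\end{prop}
\begin{proof}
Suppose first that $V$ is irreducible. We may replace $A$ by the normal closure of a non-trivial element, so that \eqref{N} holds. By Corollary \ref{descend} and Lemma \ref{iota}, the class $u=\iota\omega\in H^1(X;V^*)$ is not zero. Hard Lefschetz holds for semisimple local systems \cite[Lemma 2.6]{Si}. Together with Poincar\'e duality, it gives $b\in H^1(X;V)$ with $\operatorname{tr}(b\,u)\,\omega^{n-1}\ne0$. For dimension reasons $b\,\omega^n=0$, so
$$0=\iota(b\,\omega^n)=(\iota b)\,\omega^n-n\,b\,u\,\omega^{n-1}.$$
Thus $\iota b\in\operatorname{End}_\Gamma(V)$ is not zero. It is invertible by Schur's lemma, and we normalize it to be the identity.

Represent $b$ by a cocycle. Its values generate a finitely generated $\Z\Gamma$-submodule $A'$ of $V$ containing $A$. The quotient $A'/A$ has bounded exponent and $A'$ has finite rank, so $A'/A$ is finite. Hence $\Gamma'=b^{-1}(A)$ is a subgroup of finite index, and $\Gamma'=A\rtimes b^{-1}(0)$. Let $\delta_m$ be the endomorphism of $\Gamma'$ that multiplies $A$ by $m$. By the spectral sequence, it acts on the line $H^{2n}(\Gamma';\Q)$ by $m^q$, where $q$ does not depend on $m$. On the other hand $\delta_m$ is injective, so its degree is, up to sign, the index $|A/mA|$ of its image. A prime $\ell\nmid N$ shows that $q=r$. So $|A/\ell A|=\ell^r$ for all primes $\ell$. Now $A\otimes\Z_\ell\cong\Z_\ell^{e}\oplus\Q_\ell^{r-e}$ for some $e$, and we have just seen that $e=r$. In view of \eqref{N}, the denominators in $A$ are bounded, and $A\cong\Z^r$.

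In general, let $V_1\subset V$ be irreducible, and apply the above to $A\cap V_1$ to get $b_1\in H^1(\Gamma;V_1)$. The restriction of $b_1$ to $A$ is an equivariant projection $V\to V_1$. So every irreducible subrepresentation has a complement, and $V$ is a direct sum of irreducibles $V_j$. By induction on the rank, applied to the kernel of the projection, we find $b$ with $\iota b$ triangular and invertible, and we normalize it. The sum of the lattices found in the $A\cap V_j$ is the required subgroup.
\end{proof}

\subsection{The period map}
We recall what we need from Simpson \cite[Sections 1, 2 and 4]{Si}. Semisimple complex local systems $E$ on $X$ correspond to polystable Higgs bundles with vanishing Chern classes. The correspondence respects duals, tensor products, cohomology and cup products. Multiplying the Higgs field by $t\in\C^*$ gives a tensor autoequivalence $E\mapsto E_t$. Multiplying $(p,q)$-forms by $t^p$ gives isomorphisms $H^*(X;E)\cong H^*(X;E_t)$, which respect cup products and agree with the autoequivalence on $H^0$. If $E_t\cong E$ for some $t$ that is not a root of unity, then $E$ underlies a polarized complex variation of Hodge structure $E=\bigoplus E^p$. In that case $H^1(X;E)$ is spanned by closed forms of pure type, that is, lying in $\Omega^{1,0}(E^{p-1})\oplus\Omega^{0,1}(E^p)$ for some $p$ \cite[Section 2]{Zu}.

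\begin{prop}\label{vhs}
Every irreducible summand $E$ of $V\otimes\C$ underlies a polarized complex variation of Hodge structure of the form $E=E^{p-1}\oplus E^p$.
\end{prop}
\begin{proof}
Call an irreducible local system $E$ {\it special} if there are a class $b_E\in H^1(X;E)$ and linear maps
$$\iota_E:H^j(X;W)\to H^{j-1}(X;E^*\otimes W),$$
defined for all semisimple $W$, that satisfy the graded Leibniz rule and $\iota_Eb_E=\mathrm{id}_E$.

The summands of $V\otimes\C$ are special. Indeed, by Clifford's theorem a semisimple $W$ splits as $W^A\oplus W'$, where $A$ acts on $W'$ by a sum of non-trivial characters. Then $H^*(X;W')=0$, so $\iota$ is defined on $H^*(X;W)=H^*(X;W^A)$. Take the $E$-components of $\iota$ and of $b$.

Let $E_1,\dots,E_m$ be special and pairwise non-isomorphic. For $i\ne j$ we have $\iota_{E_i}b_{E_j}\in\operatorname{Hom}(E_i,E_j)=0$. Hence
$$\iota_{E_m}(b_{E_1}\cdots b_{E_m})=\pm\, b_{E_1}\cdots b_{E_{m-1}}\otimes\mathrm{id}_{E_m},$$
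and by induction $b_{E_1}\cdots b_{E_m}\ne0$. So $m\le2n$, and there are finitely many special local systems. If $E$ is special then so is every $E_t$. The stabilizer of $E$ in $\C^*$ therefore has finite index, and $E$ underlies a variation of Hodge structure.

Now let $E$ be a summand of $V\otimes\C$, of rank $e$. Restriction to $A$ is not zero on $H^1(X;E)$, so it is not zero on some form $\beta$ of pure type. As $E$ is irreducible, $\iota\beta:V\otimes\C\to E$ is onto. So $\beta^e\in H^e(X;\bigwedge^eE)$ restricts non-trivially to $A$. In particular the form $\beta^e$ is not zero at some point, and there the values of $\beta$ span $E$. They lie in $E^{p-1}\oplus E^p$.
\end{proof}

The Kodaira dimension does not change under finite \'etale covers. So in proving Theorem \ref{main} we may assume the following, by Proposition \ref{split} and Selberg's lemma.
\begin{itemize}
\item $A=\bigoplus_jA_j\cong\Z^r$, where each $A_j$ is normal and $A_j\otimes\Q$ is irreducible.
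\item The image $\Lambda$ of $\Gamma$ in $GL(A)$ is torsion free and has connected Zariski closure $G$.
\end{itemize}
Let $\Gamma_0$ be the kernel of $\Gamma\to\Lambda$, and let $X_0\to X$ be the corresponding covering. Then $A$ is central in $\Gamma_0$.

\begin{cor}\label{period}
The group $G$ is semisimple. There are a bounded domain $\mathcal D$, on which $\Lambda$ acts freely and properly by biholomorphisms, and a proper equivariant holomorphic map $\pi:X_0\to\mathcal D$.
\end{cor}
\begin{proof}
The group $G$ is reductive because $V$ is completely reducible. Each irreducible $E\subset V\otimes\C$ has an invariant non-degenerate Hermitian form, so $|\det_E\gamma|=1$ for $\gamma\in\Lambda$. The number $\det_E\gamma$ is an algebraic integer, and its conjugates are numbers of the same kind. By Kronecker's theorem it is a root of unity. Since $\Lambda$ is finitely generated and $G$ is connected, $\det_E=1$ on $G$. The centre of $G$ acts by scalars on each $E$, so it is finite.

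Fix a decomposition of $V\otimes\C$ into irreducibles. For each summand $E$, the holomorphic subbundle $E^p$ is a maximal definite subspace for the polarization. Such subspaces form the bounded symmetric domain of a group $U(k,l)$, which is a point if $kl=0$. Let $\mathcal D$ be the product of these domains and $\pi$ the period map. The group $\Lambda$ preserves a lattice, so it is discrete in the product of the $U(k,l)$. Being torsion free, it acts freely and properly on $\mathcal D$. Finally $\pi$ is proper because $X_0/\Lambda$ is compact.
\end{proof}

\section{The Kodaira dimension of the fibres}

Let $X_0\to\widetilde S\to\mathcal D$ be the Stein factorization of $\pi$. It descends to a map $X\to S=\widetilde S/\Lambda$ with the same fibres. Let $\widetilde S^\circ$ be the set of smooth points of $\widetilde S$ at which $\widetilde S\to\mathcal D$ is an immersion and over which $X_0\to\widetilde S$ is a submersion. It is $\Lambda$-invariant. It is connected, being the complement of a proper analytic subset in an irreducible space.

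Let $\Phi\subset X_0$ be the fibre over a point of $\widetilde S^\circ$. Put $s=\dim S$ and $k=\dim\Phi=n-s$. We use the homomorphism $\pi_1(\Phi)\to\Gamma_0$.

\subsection{Restriction to a fibre}

\begin{lemma}\label{restrict}
Let $U$ be a unitary representation of $\Gamma_0$. If the unitarily induced representation of $\Gamma$ is acyclic on $X$, then $U$ is acyclic on $\Phi$.
\end{lemma}
\begin{proof}
The $L^2$ forms on $X$ with values in the induced representation are the $U$-valued $L^2$ forms on $X_0$. By Lemma \ref{dolb}, the complex $L^2\Omega^{p,\bullet}(X_0;U)$ is exact for every $p$.

Compose $\pi$ with $s$ general affine functions vanishing at $\pi(\Phi)$. We get {\it bounded} holomorphic functions $g_1,\dots,g_s$ on $X_0$ which, on a neighbourhood $\mathcal N$ of $\Phi$, have independent differentials and common zero set $\Phi$. Consider the double complex of sheaves
$$\mathcal K^{-i,q}=\textstyle\bigwedge^i\C^s\otimes\Omega^{p,q}(U),$$
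with differentials $\bar\partial$ and contraction with $(g_1,\dots,g_s)$. Here we use forms that are locally $L^2$ together with their $\bar\partial$. Since the $g_i$ are bounded, the sections that are $L^2$ on $X_0$ together with their $\bar\partial$ form a double complex $\mathcal K_{(2)}$. It is exact in the $\bar\partial$ direction, so its total complex is exact.

The sheaves $\mathcal K^{-i,q}$ are fine. The Dolbeault lemma and the exactness of the Koszul resolution hold for Hilbert space valued functions. So on $\mathcal N$ the total complex $\mathcal K$ is quasi-isomorphic to the sheaf of holomorphic sections of $\Omega^p_{X_0}|_\Phi\otimes U$. This sheaf has compact support. Therefore
$$\Gamma_c(\mathcal N,\mathcal K)\to\Gamma(\mathcal N,\mathcal K)$$
is a quasi-isomorphism, and both sides compute $H^*(\Phi,\Omega^p_{X_0}|_\Phi\otimes U)$. But this map factors through $\mathcal K_{(2)}$. Hence $H^*(\Phi,\Omega^p_{X_0}|_\Phi\otimes U)=0$ for all $p$.

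The bundle $\Omega^p_{X_0}|_\Phi$ has a filtration with quotients $\bigwedge^i\C^s\otimes\Omega_\Phi^{p-i}$. By induction on $p$ we get $H^*(\Phi,\Omega^p_\Phi\otimes U)=0$. The holomorphic de Rham resolution now gives $H^*(\Phi;U)=0$.
\end{proof}

\subsection{Orbits of characters}
We need the following consequence of the equidistribution theorem of He and de Saxc\'e \cite{HdS}. Earlier results of this type are in \cite{GS, BQ}.

\begin{theorem}[He--de Saxc\'e]\label{orbit}
Let $\Lambda\subset GL_d(\Z)$ be a finitely generated group with connected semisimple Zariski closure, acting irreducibly on $\Q^d$. Let $V_c\subset\R^d$ be the subspace of vectors with bounded orbit. Then every point of $\R^d/\Z^d$ outside the image of $\Q^d+V_c$ has a dense orbit.
\end{theorem}

\begin{prop}\label{fibre}
Let $U$ be a unitary representation of $\Gamma_0$ on which $A$ acts by a non-trivial scalar character. Then $U$ is acyclic on $\Phi$.
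\end{prop}
\begin{proof}
Fix $j$ and let $\widehat A_j$ be the torus of unitary characters of $A_j$, written additively. Let $\Sigma\subset\widehat A_j$ be the set of $\xi$ such that some unitary representation of $\Gamma_0$, on which $A_j$ acts by $\xi$, is not acyclic on $\Phi$. We must show that $\Sigma\subset\{0\}$.

The set $\Sigma$ is closed, as one sees by taking ultraproducts. It is also $\Lambda$-invariant. Indeed, for $\gamma\in\Gamma$ the fibres $\Phi$ and $\gamma\Phi$ are isotopic in $X_0$, since $\widetilde S^\circ$ is connected. So $H^*(\Phi;U)\cong H^*(\gamma\Phi;U)$, and the latter is the cohomology of $\Phi$ with coefficients in the conjugate of $U$ by $\gamma$.

Suppose $A_j$ acts on $U$ by $\xi$. Then it acts on the induced representation by the characters in the orbit $\Lambda\xi$. If $0\notin\overline{\Lambda\xi}$, Lemma \ref{koszul} applies with the $a_i$ a basis of $A_j$. By Lemma \ref{restrict} we obtain
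\begin{equation}\label{zero}
\xi\in\Sigma\quad\Longrightarrow\quad0\in\overline{\Lambda\xi}.
\end{equation}
In particular $\Sigma$ contains no non-zero torsion point, and so it contains no point with dense orbit.

Let $\xi\in\Sigma$. By Corollary \ref{period} and Theorem \ref{orbit}, $\xi$ is the sum of a torsion point, say of order $m$, and the image of a vector in $V_c$. The closure of the image of $\Lambda$ in $GL_d(\Z/m)\times GL(V_c)$ is a compact group, and $\overline{\Lambda\xi}$ is the image of one of its orbits. So every $\Lambda$-orbit in $\overline{\Lambda\xi}$ is dense in it. By \eqref{zero} it contains the fixed point $0$. Hence $\xi=0$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a basis $z_1,\dots,z_r$ of $A$. The class $b$ of Proposition \ref{split} restricts on $\Gamma_0$ to homomorphisms $b_1,\dots,b_r\in H^1(\Gamma_0;\R)$ with $b_i(z_j)=\delta_{ij}$. By the Leray--Hirsch theorem,
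$$H^*(\Gamma_0;\R)=H^*(\Gamma_0/A;\R)\otimes\textstyle\bigwedge(b_1,\dots,b_r).$$
So the subring generated in degrees at most two is $R=R_0\otimes\bigwedge(b_1,\dots,b_r)$, where $R_0$ is the corresponding subring for $\Gamma_0/A$. Let $\iota_i$ be the odd derivation $\partial/\partial b_i$ of $R$, and put $\tau(x)=\int_\Phi x$. Because $X$ is aspherical, $\omega$ and the canonical class $K$ of $X$ define elements of $R$. The normal bundle of $\Phi$ is trivial, so $K$ restricts to $K_\Phi$.

Fix $i$. The group $A$ is central in $\Gamma_0$, so it acts by a scalar character in every irreducible unitary representation. By Proposition \ref{fibre}, the combinatorial Laplacian of $\Phi$ is invertible in every irreducible representation of the $C^*$-algebra $C^*(\Gamma_0)/(z_i+1)$. So it is invertible over this algebra, and every unitary representation with $z_i=-1$ is acyclic on $\Phi$. Thus Proposition \ref{index} applies to $\Phi$, with $\Pi=\Gamma_0/\langle z_i^2\rangle$ and $F=\langle z_i\rangle/\langle z_i^2\rangle$.

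The image of $\iota_i$ is generated by $R_0$ and the $b_j$ with $j\ne i$, and these come from $\Pi$. Since $\Td(\Phi)=1-\frac12K_\Phi+\cdots$, we get
\begin{equation}\label{two}
\tau(\iota_ix)=0,\qquad\tau(K\,\iota_ix)=0\qquad\text{for all }x\in R.
\end{equation}
Apply the first identity to $Kx$ and subtract the second. This gives $\tau((\iota_iK)\,x)=0$ for all $x\in R$. Therefore, for every $j\ge0$,
$$\tau(K^j\,\iota_ix)=\tau(\iota_i(K^jx))-j\,\tau((\iota_iK)K^{j-1}x)=0.$$
If $2(k-j)<r$, each monomial in $\omega^{k-j}$ omits some $b_i$, and so lies in the image of $\iota_i$. Hence
$$\int_\Phi K_\Phi^j\,\omega^{k-j}=0\qquad\text{whenever }k-\tfrac r2<j\le k.$$
As $K_\Phi$ is nef, this says that its numerical dimension is at most $k-r/2$. So $\kappa(\Phi)\le k-r/2$. This holds for a general fibre of $X\to S$, and the easy addition formula \cite[Theorem 6.12]{Ue} gives
$$\kappa(X)\le\kappa(\Phi)+s\le n-\frac r2.$$

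For the last assertion, an elementary amenable group of finite cohomological dimension is virtually solvable \cite{HL}. If it is non-trivial, it is infinite and so has a non-trivial characteristic abelian subgroup. This subgroup is normal in $\Gamma$, and $\kappa(X)<n$.
\end{proof}

\begin{remark}
Products of curves of positive genus show that the bound is sharp. Asphericity cannot be weakened to the condition that the universal cover is Stein. A smooth ample divisor in an abelian variety of dimension at least three is of general type and has a Stein universal cover, but its fundamental group is abelian.
\end{remark}

\section{Homotopy invariance and non-zero degree maps}

In this section $K_X$ is semiample, and we prove the three parts of Theorem \ref{formula}.

\subsection{The formula for the Kodaira dimension}
The following argument is standard; see \cite{Ko}. First note that a finite holomorphic map from a complex torus $T$ to $X$ is injective on fundamental groups. Otherwise its image in $\Gamma$ would be free abelian of smaller rank, and $\omega^{\dim T}$ would vanish on $T$.

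\begin{proof}[Proof of Theorem \ref{formula}(1)]
Let $P$ be a general fibre of the Iitaka fibration. It has dimension $n-\kappa(X)$ and torsion canonical bundle. By the decomposition theorem \cite{Be}, a finite cover of $P$ is the product of a torus and a simply connected manifold. The class $\omega$ vanishes on the second factor, which is therefore a point. So the image $H$ of $\pi_1(P)$ in $\Gamma$ is virtually $\Z^{2(n-\kappa(X))}$.

The fibration is a smooth bundle on a Zariski open subset of $X$, whose fundamental group maps onto $\Gamma$. So $H$ is normal. A characteristic free abelian subgroup $A_X$ of finite index in $H$ is then normal in $\Gamma$, and $a(\Gamma)\ge2(n-\kappa(X))$. Theorem \ref{main} is the opposite inequality.
\end{proof}

\subsection{Non-zero degree maps}
We push the normal subgroup forward, as in the proof of monotonicity for the Kodaira dimension of $3$-manifolds in \cite{Zh}.

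\begin{proof}[Proof of Theorem \ref{formula}(2)]
The image of $f_*$ has finite index. After replacing $Y$ by a finite cover, we may assume that $f_*$ is onto. The group $A'=A_X\cap\ker f_*$ is abelian and normal in $\Gamma$. If $\omega_Y$ is an ample class on $Y$, then $f^*\omega_Y$ comes from $\Gamma/A'$, because $Y$ is aspherical. Its $n$-th power is not zero, so $A'$ is trivial by Corollary \ref{descend}. Thus $f_*A_X$ is an abelian normal subgroup of $\pi_1(Y)$ of rank $2(n-\kappa(X))$. Theorem \ref{main} for $Y$ gives $\kappa(Y)\le\kappa(X)$.
\end{proof}

\subsection{The centre and torus actions}

\begin{proof}[Proof of Theorem \ref{formula}(3)]
Let $Z$ be the centre of $\Gamma$. By Proposition \ref{split}, the inclusion $Z\to Z\otimes\Q$ extends to a homomorphism on $\Gamma$. So $Z$ is finitely generated and injects into $H_1(X;\Q)$.

As $X$ has no rational curves, $\Aut^0(X)$ is an abelian variety. Its orbit maps are finite, so they embed its fundamental group in $Z$. Thus $2\dim\Aut^0(X)\le\rk Z$.

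The group $ZA_X$ is abelian and normal, so by part (1) it has the same rank as $A_X$. Hence $Z\cap A_X$ has finite index in $Z$. The Albanese map of $X$ sends the general fibres $P$ onto translates of one abelian subvariety $B$, and it follows that $2\dim B\ge\rk Z$.

Let $P_\eta$ be the generic fibre of the Iitaka fibration, defined over the function field $L$ of the base. Its canonical bundle is torsion, so $\Aut^0(P_\eta)$ is an abelian variety, and its natural map to the Albanese variety of $P_\eta$ is an isogeny. In particular it maps onto $B_L$. By Poincar\'e reducibility there is a homomorphism $B_L\to\Aut^0(P_\eta)$ with finite kernel. So $B$ acts birationally on $X$ with finite kernel. The rational map $B\times X\dashrightarrow X$ is a morphism, because $X$ has no rational curves. Hence $\dim\Aut^0(X)\ge\dim B$.
\end{proof}

Our argument uses the characters of the normal subgroup, so it does not reach beyond elementary amenable groups.

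\begin{question}
Can the fundamental group of an aspherical projective manifold of general type have a non-trivial amenable normal subgroup?
\end{question}

\end{document}
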